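# Which sets lie on a bi-Lipschitz curve or a quasicircle?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the subsets of $\mathbb R^n$ that lie on a bi-Lipschitz curve, the subsets of the plane that lie on a quasicircle, and the metric spaces that admit a bi-Lipschitz or quasisymmetric embedding into $\mathbb R$. All the answers rest on one three-point condition, which extends Ahlfors' bounded turning condition from arcs to arbitrary sets. The proof also gives a polynomial-time algorithm that embeds any finite metric space into the line with distortion polynomial in the optimum.

## 1. Introduction

### Known results

Jones [J] and Okikiolu [O] characterized the subsets of rectifiable curves in $\mathbb R^n$. The *bi-Lipschitz rectifiability problem* asks for the subsets of bi-Lipschitz curves. Honeycutt, Vellis and Zimmerman [HVZ] record that it "remains open mainly due to topological constraints".

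Extension theorems reduce the problem to deciding whether the set embeds bi-Lipschitzly in $\mathbb R$. They are due to David and Semmes [DS] for $n\ge3$, to MacManus [M1] for $n=2$, and to [HVZ] for a large class of metric spaces. They do not decide when an embedding exists. A known sufficient condition is that the Assouad dimension be less than 1 [BV, HVZ].

The quasiconformal problem has a similar history. Ahlfors [A] and Rickman [R] characterized quasicircles and quasiarcs by bounded turning, and Tukia and Väisälä [TV] treated metric arcs. At the other extreme, MacManus [M2] showed that uniformly disconnected planar sets lie on quasicircles. To my knowledge, no characterization for general sets was known in either problem. The difficulty is that a general set has no given order in which to visit its points.

### Two invariants

Write $|xy|$ for the distance in a metric space $X$ with at least two points. Let $K\ge1$. A chain $x_0,\dots,x_k$ in $X\setminus\{z\}$ **$K$-avoids** $z$ if
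$$\max\{|x_{i-1}z|,\ |x_iz|\}>K\,|x_{i-1}x_i|\qquad(1\le i\le k).$$
Three distinct points form a **$K$-asteroidal triple** if each two of them are joined by a chain in $X$ that $K$-avoids the third. Define
$$\alpha(X)=\inf\{K\ge1: X\text{ has no $K$-asteroidal triple}\},\qquad 
\Lambda(X)=\sup_S\frac{\operatorname{mst}(S)}{\operatorname{diam}S}.$$
Here $\inf\emptyset=\infty$, the set $S$ ranges over finite subsets with at least two points, and $\operatorname{mst}(S)$ is the length of a minimum spanning tree of $S$.

A circle, a tripod, and the union of a line with a point off it all have $\alpha=\infty$. The countable compact set $\{0\}\cup\{1/k,\,-1/k,\,i/k:k\in\mathbb N\}\subset\mathbb C$ has $\alpha=\infty$ and $\Lambda<\infty$. The von Koch arc has $\alpha<\infty$ and $\Lambda=\infty$.

### New results

For $E\subset\mathbb R^n$ and a dyadic cube $Q$, let
$$\beta_E(Q)=\inf_{\text{lines }\ell}\ \sup_{x\in E\cap3Q}\frac{\operatorname{dist}(x,\ell)}{\operatorname{diam}Q},$$
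with $\beta_E(Q)=0$ if $E\cap 3Q=\emptyset$.

**Theorem 1 (bi-Lipschitz rectifiability).**

(a) A set $E\subset\mathbb R^n$, $n\ge2$, lies in the image of a bi-Lipschitz map $\mathbb R\to\mathbb R^n$ if and only if $\alpha(E)<\infty$ and there is a constant $C$ such that
$$\sum_{Q\subset Q_0}\beta_E(Q)^2\operatorname{diam}Q\le C\operatorname{diam}Q_0\quad\text{for every dyadic cube }Q_0.\tag{1}$$

(b) Let $Z$ be a complete Ahlfors $q$-regular space supporting a $p$-Poincaré inequality with $1<p\le q-1$, such as a Heisenberg group. A set $E\subset Z$ lies in a bi-Lipschitz image of an interval if and only if $\alpha(E)<\infty$ and $\Lambda(E)<\infty$.

**Theorem 2 (subsets of quasicircles).** A set $E\subset\mathbb C$ can be mapped into $\mathbb R$ by a quasiconformal homeomorphism of $\mathbb C$ if and only if $\alpha(E)<\infty$. The least dilatation and $\alpha(E)$ are bounded in terms of each other.

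Consequently, a subset of the Riemann sphere lies on a quasicircle if and only if, after a Möbius map sends one of its points to $\infty$, the remaining points have $\alpha<\infty$.

**Theorem 3 (embeddings into the line).** Let $X$ be any metric space, and let $D(X)$ be the least distortion of a bi-Lipschitz embedding $X\to\mathbb R$.

(a) For an absolute constant $C$,
$$\max\{\alpha(X),\Lambda(X)\}\le D(X)\le C\,\alpha(X)^{56}\Lambda(X).$$

(b) $X$ embeds quasisymmetrically in $\mathbb R$ if and only if $X$ is doubling and $\alpha(X)<\infty$.

These theorems come from an ordering theorem. A linear order on $X$ is **$m$-monotone**, where $m\ge1$, if
$$\max\{|xy|,|yz|\}\le m|xz|\qquad\text{whenever }x<y<z.$$
Spaces with such an order are the monotone spaces of [NZ]. Let $m(X)$ be the infimum of the possible $m$.

**Theorem 4 (ordering).** Every metric space satisfies $\alpha(X)\le m(X)\le C\alpha(X)^{28}$, with $C$ absolute.

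**Corollary 5.** There is a polynomial-time algorithm that embeds any finite metric space $X$ into $\mathbb R$ with distortion $O(D(X)^{15})$.

A bound $D^{O(1)}$ was known for weighted trees [BCIS]. For general metrics, the earlier algorithms depend on the ratio of the largest to the smallest distance, either in the distortion [BCIS, BIS] or in the running time [NR]. Approximating $D(X)$ within a small power of $|X|$ is NP-hard [BCIS]. I have not tried to optimize the exponents.

### Sources of ideas

Asteroidal triples come from the theory of interval graphs [LB]. Laurent, Seminaroti and Tanigawa [LST] introduced the case $K=1$ of the definition above. They proved that a finite dissimilarity has a 1-monotone (Robinson) order if and only if it has no such triple. Theorem 4 is a version of their exact theorem that is stable under bi-Lipschitz changes of metric. The end point in Lemma 2.2 and the islands of Section 3 are coarse analogues of their critical elements and homogeneous sets. Orienting pairs consistently before constructing an order goes back to Gallai [G].

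Chepoi and Seston [CS] gave an approximation algorithm for Robinson orders. Applied to logarithms of distances, it could replace Section 3 in the proof of Corollary 5, with a larger exponent. The colouring argument in Section 6 is of the kind used in [DS, HVZ].

## 2. From triples to tournaments

In Sections 2 and 3 the space $X$ is finite, until the proof of Theorem 4. A *$\rho$-chain* is a chain with steps of length at most $\rho$. This defines *$\rho$-connected sets* and *$\rho$-components*. Let $u(x,y)$ be the least $\rho$ for which a $\rho$-chain joins $x$ to $y$. Then $u$ is an ultrametric and $u(x,y)\le|xy|$.

A *tournament* is a function $\sigma(x,y)=-\sigma(y,x)\in\{\pm1\}$ on pairs of distinct points. It is **$K$-coherent** if, for distinct $x,y,z$,
$$\max\{|xz|,|yz|\}>K|xy|\quad\Longrightarrow\quad\sigma(x,z)=\sigma(y,z).$$
A $K$-monotone order is the same thing as a transitive $K$-coherent tournament.

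**Proposition 2.1.** If $X$ has no $K$-asteroidal triple, then it has a $3201K^4$-coherent tournament.

For the rest of this section assume that $X$ has no $K$-asteroidal triple, and put $L=4K^3$. Write $x\sim_z y$ if some chain in $X$ from $x$ to $y$ $K$-avoids $z$. This is an equivalence relation on $X\setminus\{z\}$.

A *$\rho$-orientation* of $Y\subset X$ is an antisymmetric sign $\sigma(x,y)$, defined for $x,y\in Y$ with $|xy|>L\rho$, such that
$$\sigma(x,z)=\sigma(y,z)\quad\text{whenever both are defined and }x\sim_z y.\tag{2}$$

**Lemma 2.2.** Every $\rho$-connected set $Y$ has a $\rho$-orientation.

*Proof.* We may assume that $\operatorname{diam}Y>L\rho$. Choose a largest $\rho$-connected set $U\subset Y$ for which some $e\in Y$ satisfies $\operatorname{dist}(e,U)>K\rho$. Some $v\in Y\setminus U$ lies within $\rho$ of $U$. By maximality, every point of $Y$ is within $K\rho$ of $U\cup\{v\}$, and hence within $2K\rho$ of $U$.

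Put $R=2K^2\rho$. If $x\in Y$ and $|xe|>R$, the step from $x$ to a nearest point of $U$ avoids $e$. So does every $\rho$-chain in $U$. Therefore
$$x\sim_e y\quad\text{for all }x,y\in Y\text{ with }|xe|,|ye|>R.\tag{3}$$

Fix a $\rho$-chain in $Y$ that starts at $e$ and visits every point of $Y$. If $|xy|>L\rho$, the closed balls $\bar B(x,R)$ and $\bar B(y,R)$ are disjoint. Set $\sigma(x,y)=1$ if the chain meets the first ball before the second, and $\sigma(x,y)=-1$ otherwise. Then
$$\sigma(x,y)=1\quad\Longrightarrow\quad |ey|>R\ \text{ and }\ e\sim_y x.\tag{4}$$
Indeed, follow the chain until it meets $\bar B(x,R)$ and then jump to $x$. The initial part stays farther than $R$ from $y$, and the jump avoids $y$ because $|xy|>KR$.

Suppose (2) fails. After exchanging $x$ and $y$ if necessary, we have $\sigma(x,z)=\sigma(z,y)=1$ and $x\sim_z y$. By (4), $e\sim_z x\sim_z y$ and $e\sim_y z$. By (4) and (3), $y\sim_e z$. Thus $e,y,z$ is a $K$-asteroidal triple, a contradiction. ∎

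**Lemma 2.3.** If $\sigma$ and $\sigma'$ are $\rho$-orientations of a $\rho$-connected set $Y$, then $\sigma\sigma'$ is constant on the pairs with $|xy|>20L\rho$.

*Proof.* The function $\tau=\sigma\sigma'$ is symmetric and satisfies (2). Call two points *far* if their distance exceeds $L\rho$.

Let $x,y,z\in Y$ be pairwise far. Follow a $\rho$-chain from $z$ until it first comes within $K\rho$ of $x$ or $y$, and then jump to that point. This shows that $z\sim_y x$ or $z\sim_x y$. Hence $\tau(x,y)$ equals $\tau(z,y)$ or $\tau(x,z)$. By symmetry each of the three values equals another one, so all three are equal.

Now let $|xy|,|x'y'|>20L\rho$. A $\rho$-chain from $x$ to $y$ contains five points at mutual distances greater than $2L\rho$. One of them, $z$, is far from all of $x,y,x',y'$. One of $x,y$, say $x$, is far from $x'$. The previous paragraph gives
$$\tau(x,y)=\tau(x,z)=\tau(x',z)=\tau(x',y').\qquad∎$$

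*Proof of Proposition 2.1.*

**Step 1: matching the scales.** For each $k\in\mathbb Z$, choose a $2^k$-orientation $\sigma_k$ on each $2^k$-component. For large $k$ its domain is empty. On a $2^{k-1}$-component, both $\sigma_k$ and $\sigma_{k-1}$ restrict to $2^k$-orientations. Working downwards in $k$ and changing signs on components, we may therefore assume by Lemma 2.3 that
$$\sigma_{k-1}(x,y)=\sigma_k(x,y)\quad\text{if }u(x,y)\le2^{k-1}\text{ and }|xy|>20L\,2^k .$$

Call $k$ *admissible* for $(x,y)$ if $u(x,y)\le2^k<|xy|/(20L)$. All admissible $k$ give the same value of $\sigma_k(x,y)$, which we denote by $\sigma_*(x,y)$. Put $N=40L$. Then
$$x\sim_z y\ \text{ and }\ \min\{|xz|,|yz|\}>N\max\{u(x,z),u(y,z)\}\quad\Longrightarrow\quad\sigma_*(x,z)=\sigma_*(y,z),\tag{5}$$
because the two pairs have a common admissible $k$.

**Step 2: blocks.** Given $x\ne y$, put $t=u(x,y)$, and let $A$ and $B$ be the $\frac{t}{2K}$-components of $x$ and $y$. Call $A\times B$ a *block*. Since $u$ is an ultrametric, $u=t$ on $A\times B$. So the blocks partition the ordered pairs of distinct points, and $B\times A$ is a block different from $A\times B$. Since $\operatorname{dist}(A,B)\ge t$, we have $a\sim_b a'$ and $b\sim_a b'$ for all $a,a'\in A$ and $b,b'\in B$.

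Call a pair $(a,b)$ *long* if $|ab|>10Nu(a,b)$. We claim that two long pairs $(a,b),(a',b')\in A\times B$ have the same sign $\sigma_*$.

There is a point $a''\in A$ with $|a''b|,|a''b'|>Nt$. Indeed, if $|a'b|>Nt$, take $a''=a'$. Otherwise $|aa'|>9Nt$. A $t$-chain in $A$ from $a$ to $a'$ then contains three points at mutual distances greater than $2Nt$, and one of them serves. Now (5) proves the claim:
$$\sigma_*(a,b)=\sigma_*(a'',b)=\sigma_*(a'',b')=\sigma_*(a',b').$$

**Step 3: the tournament.** Define $\sigma$ to be constant on each block. If the block contains long pairs, use their sign $\sigma_*$. On the other blocks choose signs arbitrarily, subject to antisymmetry.

Suppose that $x,y,z$ are distinct and $|xz|>(20NK+1)|xy|$. If $|xy|\le u(x,z)/(2K)$, then $(x,z)$ and $(y,z)$ lie in the same block. Otherwise $u(x,z)$ and $u(y,z)$ are both less than $2K|xy|$, while $|xz|,|yz|>20NK|xy|$. Then both pairs are long and (5) applies. In either case $\sigma(x,z)=\sigma(y,z)$. Finally, $20NK+1\le3201K^4$. ∎

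## 3. From tournaments to orders

**Proposition 3.1.** From a $K$-coherent tournament on $X$ one can construct, in polynomial time, a $161K^7$-monotone order.

Write $x\to y$ if $\sigma(x,y)=1$. Coherence says that
$$x\to z\to y\quad\Longrightarrow\quad\max\{|xz|,|zy|\}\le K|xy|.\tag{6}$$
In particular, any two sides of a directed triangle have ratio at most $K$.

Put $M=4K^3$. An **island** is a set which, for some $\rho>0$, is a $\rho$-component of diameter at most $M\rho$. Any two islands are nested or disjoint. The singletons and $X$ are islands, and every island $A\neq X$ satisfies
$$\operatorname{diam}A\le M\operatorname{dist}(A,X\setminus A).\tag{7}$$
The next lemma shows that each failure of transitivity produces islands.

**Lemma 3.2.** Let $a$ and $b$ be two vertices of a directed triangle. Then, for some $\rho\ge|ab|/(2K^3)$, the $\rho$-component of $a$ is an island that does not contain $b$.

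*Proof.* Let $c$ be the third vertex. Put $s=|bc|\ge|ab|/K$ and $\rho=s/(2K^2)$. Let $T$ be the set of points that form a directed triangle with $b$ and $c$. Each $v\in T$ satisfies $s/K\le|vb|,|vc|\le Ks$.

If $v\in T$ and $|vw|\le\rho$, coherence gives $\sigma(w,b)=\sigma(v,b)$ and $\sigma(w,c)=\sigma(v,c)$, so $w\in T$. Thus the $\rho$-component of $a$ lies in $T$. Finally, $b\notin T$ and $\operatorname{diam}T\le2Ks=M\rho$. ∎

*Proof of Proposition 3.1.* An island $A$ with at least two points is partitioned by its *children* $A_1,A_2,\dots$, the maximal islands properly contained in it. Choose points $a_i\in A_i$. Number the children so that the out-degrees of $a_1,a_2,\dots$, in the tournament restricted to these points, are nonincreasing. Then
$$i<l\ \text{ and }\ a_l\to a_i\quad\Longrightarrow\quad a_i\text{ and }a_l\text{ lie in a directed triangle.}\tag{8}$$
Otherwise every out-neighbour of $a_i$ would be an out-neighbour of $a_l$, and $a_l$ would have the larger out-degree.

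Order $X$ lexicographically along the tree of islands, so that every island is an interval. The tree and the order are computable in polynomial time.

Let $x<y<x'$ and $\delta=|xx'|$. Let $A$ be the smallest island containing $x$ and $x'$. Then $x\in A_i$, $y\in A_l$ and $x'\in A_j$, where $i\le l\le j$ and $i<j$. By (7), $A_i$ and $A_j$ have diameter at most $M\delta$. This settles the cases $l=i$ and $l=j$, and shows that $|a_ia_j|\le3M\delta$.

Suppose that $i<l<j$. We claim that
$$\min\{|a_la_i|,|a_la_j|\}\le3KM\delta .$$
If $a_i\to a_l\to a_j$, this follows from (6). Otherwise, by (8), $a_l$ lies in a directed triangle with one of $a_i,a_j$, say $a_i$. Lemma 3.2 gives $\rho\ge|a_ia_l|/(2K^3)$ such that the $\rho$-component $B$ of $a_i$ is an island missing $a_l$. Hence $B\subsetneq A$, and so $B\subset A_i$. Thus $A_i$ either equals $B$ or is a $\rho'$-component with $\rho'>\rho$. In both cases $\delta\ge\operatorname{dist}(A_i,X\setminus A_i)>\rho$. This proves the claim.

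It follows that $|xa_l|\le5KM\delta$. By (7), $\operatorname{diam}A_l\le M|xa_l|$. Hence $|xy|\le10KM^2\delta=160K^7\delta$, and $|yx'|\le161K^7\delta$. ∎

*Proof of Theorem 4.* In an $m$-monotone order, a chain that $m$-avoids $z$ stays on one side of $z$. So no chain joining the outer points of a triple can $m$-avoid the middle one. This gives $\alpha(X)\le m(X)$.

Conversely, suppose that $X$ has no $K$-asteroidal triple. By Propositions 2.1 and 3.1, each finite subset has a $CK^{28}$-monotone order. The linear orders on $X$ form a compact subset of $\{0,1\}^{X\times X}$. Those that are $CK^{28}$-monotone on a given finite set form a closed subset, and these subsets have the finite intersection property. Any order in their intersection is $CK^{28}$-monotone on $X$. ∎

## 4. Embeddings into the line

We repeatedly use the following consequence of $m$-monotonicity:
$$\operatorname{diam}\{z:x\le z\le y\}\le2m|xy|.\tag{9}$$

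**Lemma 4.1.** Let $X=\{x_1<\dots<x_n\}$ be $m$-monotone, and put $f(x_j)=\sum_{k<j}|x_kx_{k+1}|$. Then
$$|xy|\le|f(x)-f(y)|\le4m^2\Lambda(X)\,|xy|\qquad(x,y\in X).$$

*Proof.* The first inequality is the triangle inequality. For the second, let $x<y$, let $S$ be the order interval from $x$ to $y$, and let $T$ be a minimum spanning tree of $S$. A *gap* is a pair of consecutive points of $S$. An edge of $T$ with endpoints $v<w$ *spans* the gap $(x_k,x_{k+1})$ if $v\le x_k$ and $x_{k+1}\le w$.

Any $h$ gaps cut $S$ into $h+1$ nonempty intervals. At least $h$ edges of $T$ join different intervals, and each such edge spans one of the $h$ gaps. By Hall's marriage theorem, we can assign distinct edges to the gaps so that each edge spans its gap. By (9), a gap is at most $2m$ times as long as its edge. Therefore
$$f(y)-f(x)\le2m\operatorname{mst}(S)\le2m\Lambda(X)\operatorname{diam}S\le4m^2\Lambda(X)|xy|.\qquad∎$$

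*Proof of Theorem 3(a).* Suppose that $|xy|\le|f(x)-f(y)|\le D|xy|$. The order induced by $f$ is $D$-monotone, so $\alpha(X)\le D$. The path visiting a finite set $S$ in this order has length at most $\operatorname{diam}f(S)\le D\operatorname{diam}S$, so $\Lambda(X)\le D$.

For finite subsets of $X$, the upper bound follows from Theorem 4 and Lemma 4.1. Normalize these embeddings to be noncontracting and to vanish at a fixed point of $X$. By Tychonoff's theorem they have a pointwise cluster point, which satisfies the same bounds on all of $X$. ∎

*Proof of Corollary 5.* For given $K$, a $K$-coherent tournament is a solution of $O(|X|^3)$ equations of the forms $\sigma(x,y)=-\sigma(y,x)$ and $\sigma(x,z)=\sigma(y,z)$. Such a system is solved, or found inconsistent, by propagating signs. It changes only when $K$ passes one of the ratios $|xz|/|xy|$. So we can find the least feasible $K\ge1$, and a tournament for it, in polynomial time.

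An optimal embedding shows that $K\le D(X)$. Proposition 3.1 and Lemma 4.1 then give an embedding of distortion at most $4(161K^7)^2\Lambda(X)=O(D(X)^{15})$. ∎

Recall that an injection $f$ is *$\Theta$-quasisymmetric*, where $\Theta$ is a homeomorphism of $[0,\infty)$, if
$$|f(x)f(y)|\le\Theta(|xy|/|xz|)\,|f(x)f(z)|\qquad(x\ne z).\tag{10}$$
An arc has *$C$-bounded turning* if the subarc between any two points $s,t$ has diameter at most $C|st|$. By [TV, Theorem 4.9], a doubling arc of bounded turning is quasisymmetrically equivalent to $[0,1]$, with $\Theta$ depending only on the two constants.

*Proof of Theorem 3(b).* The doubling property is a quasisymmetric invariant [TV]. If $f:X\to\mathbb R$ is quasisymmetric, then (10) for $f^{-1}$ shows that the induced order is monotone. This proves necessity.

For sufficiency, Theorem 4 gives an $m$-monotone order. Let $S=\{x_1<\dots<x_n\}\subset X$. Glue to $S$ a segment $e_i$ of length $|x_ix_{i+1}|$ between $x_i$ and $x_{i+1}$, for each $i<n$. The result is a metric arc $J$ containing $S$ isometrically. For $s,t$ on different segments, $|st|$ is the minimum of $|sa|+|ab|+|bt|$ over the endpoints $a,b$ of the respective segments. By (9), the subarc between $a$ and $b$ has diameter at most $4m|ab|$. Hence $J$ has $4m$-bounded turning.

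To see that $J$ is doubling, consider a ball $B=B(s,r)$. Apart from a segment containing $s$, each segment meets $B$ in at most two subsegments of length at most $r$, each starting at an endpoint in $S\cap B$. The segments shorter than $r/4$ contribute only points within $r/4$ of $S\cap B$. The left endpoints of the longer segments are $\frac r{4m}$-separated by monotonicity, and so are their right endpoints. Thus only boundedly many of the longer segments have an endpoint in $B$. It follows that $B$ is covered by boundedly many balls of radius $r/2$, with a bound independent of $S$.

So all finite subsets of $X$ embed $\Theta$-quasisymmetrically in $\mathbb R$, with a common $\Theta$. Normalize the embeddings to send two fixed points to $0$ and $1$. By (10) they are pointwise bounded. A pointwise cluster point satisfies (10) and is nonconstant, and is therefore injective. ∎

## 5. Proof of Theorem 1

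We use the following published results.

* Every bi-Lipschitz map from a subset of $\mathbb R$ into $\mathbb R^n$, $n\ge2$, extends to a bi-Lipschitz map on $\mathbb R$ ([DS, Proposition 17.1] and [M1]).
* If $Z$ is as in Theorem 1(b), every bi-Lipschitz map from a subset of $\mathbb R$ into $Z$ extends to a bi-Lipschitz map on an interval [HVZ, Theorem 1.2].
* For bounded $S\subset\mathbb R^n$, the least length of a continuum containing $S$ is comparable to $\operatorname{diam}S+\sum_Q\beta_S(Q)^2\operatorname{diam}Q$, with constants depending only on $n$ [J, O].

By the first two results, in both parts of the theorem $E$ lies on a curve of the required kind if and only if $D(E)<\infty$. Theorem 3(a) now gives (b). For (a), it remains to show that (1) is equivalent to $\Lambda(E)<\infty$. For finite $S$, the least length in the third result lies between $\frac12\operatorname{mst}(S)$ and $\operatorname{mst}(S)$.

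Assume (1), and let $S\subset E$ be finite. Only cubes with $3Q\cap S\neq\emptyset$ contribute to the sum for $S$. Those with $\operatorname{diam}Q\le\operatorname{diam}S$ lie in boundedly many dyadic cubes of diameter comparable to $\operatorname{diam}S$. Since $\beta_S\le\beta_E$, they contribute $O(\operatorname{diam}S)$. There are boundedly many larger ones in each generation, and they satisfy $\beta_S(Q)\le\operatorname{diam}S/\operatorname{diam}Q$. So they also contribute $O(\operatorname{diam}S)$. Hence $\Lambda(E)<\infty$.

Conversely, take finitely many dyadic cubes $Q\subset Q_0$. Choose a finite set $S\subset E\cap3Q_0$ so dense in each $E\cap3Q$ that $\beta_S(Q)\ge\frac12\beta_E(Q)$. The corresponding part of the sum in (1) is at most $C_n\operatorname{mst}(S)\le3C_n\Lambda(E)\operatorname{diam}Q_0$. This proves (1). ∎

## 6. Proof of Theorem 2

Quasiconformal homeomorphisms of $\mathbb C$ are quantitatively quasisymmetric, so necessity follows as in Theorem 3(b). Normalized quasiconformal maps of bounded dilatation form a compact family. By Theorem 4, it therefore suffices to prove the following statement.

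> Every finite set $E\subset\mathbb C$ with an $m$-monotone order is mapped into $\mathbb R$ by a quasiconformal map whose dilatation is bounded in terms of $m$.

We split $E$ into a tree of clusters surrounded by annuli, straighten one representative from each child of a cluster, and glue the resulting maps.

In this section, quasiconformal maps are orientation-preserving homeomorphisms of $\mathbb C$, and a *quasiline* is the image of $\mathbb R$ under such a map. The constants in $\lesssim$ and $\approx$, and the word "uniformly", refer to bounds depending only on $m$, unless stated otherwise. The closed $\delta$-neighbourhood of $A$ is $N_\delta(A)$.

We use the measurable Riemann mapping theorem, Teichmüller's modulus estimate and Słodkowski's extension theorem for holomorphic motions (see [LV, AIM]). We also use two classical facts.

* **Eilenberg's criterion** [E]. A compact set $F\subset\mathbb C\setminus\{p,q\}$ does not separate $p$ from $q$ if $(z-p)/(z-q)$ has a continuous logarithm on $F$. It does not separate $p$ from $\infty$ if $z-p$ has one.
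* **The Ahlfors–Rickman theorem** [A, R; see also LV, §II.8]. A planar arc of $C$-bounded turning lies on a quasiline whose dilatation depends only on $C$.

### 6.1. A path through a monotone set

In Sections 6.1 and 6.2, $A=\{a_1<\dots<a_n\}\subset\mathbb C$ is $m$-monotone.

**Lemma 6.1.**

(a) If $\operatorname{dist}(p,A)>2m\delta$, then $N_\delta(A)$ does not separate $p$ from $\infty$.

(b) Every disc $B(z,r)$ contains a point at distance greater than $r/(10m)$ from $A$.

(c) Let $x\in\{a_i,a_{i+1}\}$ and $r\le2|a_i-a_{i+1}|$. Any two points $p,q\in B(x,r)$ at distance greater than $10m\delta$ from $A$ are joined by a polygonal path in $B(x,3mr)\setminus N_\delta(A)$.

*Proof.* Let $g(z)=z-p$ in (a), and $g(z)=(z-p)/(z-q)$ in (c). The discs $\Delta_j=\bar B(a_j,2m\delta)$ contain no zero or pole of $g$. Call a segment $[a_k,a_{k+1}]$ *short* if it lies in some $\Delta_j$.

Suppose that we have chosen values $\lambda_k$ of $\log g(a_k)$ so that $\lambda_k$ continues to $\lambda_{k+1}$ along every short segment. Extend $\lambda_k$ to a branch of $\log g$ on $\bar B(a_k,\delta)$. If two of these discs, with indices $j<k$, meet, then $a_j,\dots,a_k\in\Delta_j$ by monotonicity. The branch on $\Delta_j$ with value $\lambda_j$ at $a_j$ then has value $\lambda_k$ at $a_k$. Hence the branches agree on overlaps and define a continuous logarithm of $g$ on $N_\delta(A)$.

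(a) Choose the $\lambda_k$ successively and apply Eilenberg's criterion.

(b) Suppose not. Put $\delta=r/(10m)$ and $A'=A\setminus B(z,r/4)$. Then $N_\delta(A')$ contains the circle $\partial B(z,r/2)$. This contradicts (a) for $A'$ and $p=z$.

(c) Here $10m\delta<r$. Short segments thus have length less than $r/2$, and $[a_i,a_{i+1}]$ is not short. Fix a branch $\operatorname{Log}g$ on $\mathbb C\setminus B(x,r)$.

Go through $a_1,\dots,a_i$ in this order. Put $\lambda_k=\operatorname{Log}g(a_k)$ as long as no point of $B(x,2r)$ has been reached. From then on, choose the values by continuation along short segments, and arbitrarily after other segments. Do the same for $a_n,\dots,a_{i+1}$. The resulting values are compatible along all short segments.

Each point where $\operatorname{Log}g$ was not used lies, in the order, weakly between $x$ and a point of $B(x,2r)$. It is therefore within $2mr$ of $x$, and its $\delta$-disc misses the circle $\partial B(x,3mr)$. So $g$ has a continuous logarithm on $N_\delta(A)\cup\partial B(x,3mr)$. By Eilenberg's criterion, this set does not separate $p$ from $q$. ∎

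Below, $\gamma[s,t]$ is the image of the interval with endpoints $s$ and $t$, in either order.

**Lemma 6.2.** There is a path $\gamma:[1,n]\to\mathbb C$, made of countably many segments, with $\gamma(i)=a_i$ and the following properties.

(P1) $\operatorname{diam}\gamma[i,i+1]\lesssim|a_i-a_{i+1}|$.

(P2) For each $t$ there is $\hat t\in\{\lfloor t\rfloor,\lceil t\rceil\}$ with $\operatorname{diam}\gamma[t,\hat t]\lesssim\operatorname{dist}(\gamma(t),A)$.

(P3) For a constant $C_1=C_1(m)\ge m$ and all $s,t$,
$$\operatorname{diam}\gamma[s,t]\le C_1\big(|\gamma(s)-\gamma(t)|+\operatorname{dist}(\gamma(s),A)\big).$$

*Proof.* Fix $i$, and put $\ell=|a_i-a_{i+1}|$ and $r_k=2^{1-k}\ell$. By Lemma 6.1(b), there is $p_0\in B(a_i,\ell)$ at distance $\gtrsim\ell$ from $A$. For each $x\in\{a_i,a_{i+1}\}$, choose likewise points $p_k\in B(x,r_k)$, $k\ge1$, at distance $\gtrsim r_k$ from $A$. By Lemma 6.1(c), we can join $p_k$ to $p_{k+1}$ inside $B(x,3mr_k)$ by a path at distance $\gtrsim r_k$ from $A$.

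These paths concatenate to a path from $p_0$ to $x$. The two choices of $x$ together give $\gamma$ on $[i,i+1]$. Properties (P1) and (P2) hold by construction.

By (P1) and (9), $\operatorname{diam}\gamma[\hat s,\hat t]\lesssim|\gamma(\hat s)-\gamma(\hat t)|$. Combining this with (P2) at $s$ and at $t$ gives (P3). ∎

### 6.2. Straightening a set of representatives

**Proposition 6.3.** There is a constant $C_2=C_2(m)\ge1$ with the following property. Let $P\subset A$ have at least two points, let $\kappa>0$, and assume:

(H) If $\emptyset\ne I\subsetneq A$ and $r>0$ satisfy $\operatorname{dist}(I,A\setminus I)\ge r$ and $\operatorname{diam}I\le C_2r$, then $P\cap I$ is $\kappa r$-separated.

Then $P$ lies on a quasiline whose dilatation depends only on $m$ and $\kappa$.

*Proof.* Normalize so that $a_1=0$ and $a_n=1$. Let $\eta(z)$ be the distance from $z$ to the second nearest point of $P$. This function is positive and 1-Lipschitz, and $\eta\ge\operatorname{dist}(\cdot,A)$. For $p\in P$ we have $\eta(p)=\operatorname{dist}(p,P\setminus\{p\})$.

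**Step 1: a quasiline near $\gamma$.** Put $\theta=1/(24C_1)$. Tile the plane by the maximal closed dyadic squares $Q$ with $\operatorname{diam}Q\le\theta\min_Q\eta$. By maximality,
$$\tfrac14\theta\eta(z)\le\operatorname{diam}Q\le\theta\eta(z)\qquad(z\in Q).$$
Let $G$ be the graph formed by the sides of the squares, with all corners as vertices. Since $\eta(0),\eta(1)\le2m$, the points $0$ and $1$ are vertices.

In each square, project $\gamma$ radially onto the boundary from an interior point not on $\gamma$. We obtain a path $\tilde\gamma$ in $G$ from $0$ to $1$ with
$$|\tilde\gamma(t)-\gamma(t)|\le\theta\,\eta(\gamma(t)).\tag{11}$$

Erase its loops. That is, take a minimal closed set $T\subset[1,n]$, containing $1$ and $n$, such that $\tilde\gamma(s)=\tilde\gamma(t)$ for every complementary interval $(s,t)$. Then $\Sigma=\tilde\gamma(T)$ is a simple edge path from $0$ to $1$. For $s,t\in T$, its subarc between $z=\tilde\gamma(s)$ and $w=\tilde\gamma(t)$ lies in $\tilde\gamma[s,t]$.

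We check that $\Sigma$ has uniformly bounded turning. The side lengths of all squares meeting $B(z,\eta(z)/2)$ are multiples of one dyadic number $h\approx\eta(z)$, with $h\le\eta(z)/2$. If $|z-w|<h$, then $z$ and $w$ lie on one edge of $\Sigma$ or on two consecutive edges, and the subarc between them has diameter $|z-w|$.

If $|z-w|\ge h$, then $\eta\lesssim|z-w|$ at $z$, $w$, $\gamma(s)$ and $\gamma(t)$. By (11) and (P3), $\operatorname{diam}\gamma[s,t]\lesssim|z-w|$. Hence $\eta\lesssim|z-w|$ on $\gamma[s,t]$, and (11) gives $\operatorname{diam}\tilde\gamma[s,t]\lesssim|z-w|$.

By the Ahlfors–Rickman theorem, $\Sigma$ lies on a quasiline $\Gamma$ of uniformly bounded dilatation.

**Step 2: each point of $P$ is close to $\Gamma$.** We show that each $p\in P$ is joined to $\Gamma$ by a path $\omega_p$ such that
$$\operatorname{diam}\omega_p\lesssim\eta(p)\quad\text{and}\quad\eta\approx\eta(p)\text{ on }\omega_p.\tag{12}$$
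For the rest of this proof, implicit constants may also depend on $\kappa$.

Let $p=\gamma(j)$ with $j$ an integer. If $j\in T$, use the segment from $p$ to $\tilde\gamma(j)$. Otherwise $j$ lies in a complementary interval $(s,t)$ of $T$. Put $r=\eta(\gamma(s))$. By (11), $|\gamma(s)-\gamma(t)|\le3\theta r=r/(8C_1)$. So (P3) gives
$$\operatorname{diam}\gamma[s,t]\le r/8+C_1\operatorname{dist}(\gamma(s),A)\le2C_1r.\tag{13}$$
It suffices to show that $\eta\gtrsim r$ on $\gamma[s,t]$. We can then follow $\gamma$ from $p$ to $\gamma(s)$ and add the segment to $\tilde\gamma(s)$.

If $\operatorname{dist}(\gamma(s),A)\le r/(4C_1)$, then (13) gives $\eta\ge r/2$ on $\gamma[s,t]$.

Otherwise both $\gamma(s)$ and $\gamma(t)$ are at distance at least $r/(8C_1)$ from $A$. In particular, $s$ and $t$ are not integers. Let $I=\{a_k:s<k<t\}$, which contains $p$ but not $a_1$. By (P1), the distances $|a_{\lfloor s\rfloor}-a_{\lceil s\rceil}|$ and $|a_{\lfloor t\rfloor}-a_{\lceil t\rceil}|$ are at least a fixed multiple of $r$. By (9), it follows that $\operatorname{dist}(I,A\setminus I)\ge cr$, where $c\in(0,1)$ depends only on $m$.

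**Define $C_2=2C_1/c$.** By (13) and (H), the set $P\cap I$ is $\kappa cr$-separated. Hence $\eta\gtrsim r$ on $I$. Also $\eta\ge r/2$ at $\gamma(s)$ and $\gamma(t)$.

Now let $\tau\in[s,t]$. The interval between $\tau$ and $\hat\tau$ contains $s$, $t$, or an integer of $(s,t)$. So $\gamma[\tau,\hat\tau]$ contains a point where $\eta\gtrsim r$. By (P2), this set has diameter $\lesssim\eta(\gamma(\tau))$. Since $\eta$ is 1-Lipschitz, $\eta(\gamma(\tau))\gtrsim r$. This proves (12).

**Step 3: pushing $P$ onto $\Gamma$.** Prolong $\omega_p$ by a subarc of $\Gamma$ of diameter $\approx\eta(p)$, keeping (12). Let $U_p$ be the open neighbourhood of $\omega_p$ of radius $\frac12\min_{\omega_p}\eta$. If $U_p$ meets $U_{p'}$, then $\eta(p')\approx\eta(p)$ and $|p-p'|\lesssim\eta(p)$. Since $\eta(p')$ is the distance from $p'$ to the rest of $P$, each $U_p$ meets only boundedly many others.

We can therefore choose points $q_p\in\omega_p\cap\Gamma$ one at a time, each at distance $\gtrsim\eta(p)$ from $P$ and from the points already chosen. Distinct points $z,z'$ of the set $W=P\cup\{q_p:p\in P\}$ then satisfy $|z-z'|\gtrsim\eta(z)$.

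Reroute $\omega_p$ along small circles around the points of $W\setminus\{p,q_p\}$. This gives a path from $p$ to $q_p$, of diameter $\lesssim\eta(p)$, at distance $\gtrsim\eta(p)$ from those points and from $\mathbb C\setminus U_p$. Move $p$ to $q_p$ by boundedly many uniformly quasiconformal maps, each supported in a small disc centred on this path. Their composition $\phi_p$ has bounded dilatation, is the identity outside $U_p$, fixes $W\setminus\{p,q_p\}$, and sends $p$ to $q_p$.

Colour $P$ with boundedly many colours so that sets $U_p$ of the same colour are disjoint. Compose the maps $\phi_p$, one colour after another. The result has bounded dilatation and sends each $p$ to $q_p\in\Gamma$. The preimage of $\Gamma$ is the required quasiline. ∎

### 6.3. Clusters

We return to the finite $m$-monotone set $E$. For $\rho\in2^{\mathbb Z}$, tile the plane by regular hexagons of side $\rho/100$. Let $H_\rho$ be the union of the closed hexagons that meet $N_\rho(E)$. Each component of $H_\rho$ has connected interior, and $\partial H_\rho$ consists of Jordan polygons at mutual distance at least $\rho/100$.

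The open $\rho/400$-neighbourhood of each such polygon is an annulus contained in $\{0.9\rho<\operatorname{dist}(\cdot,E)<1.1\rho\}$. All these annuli, over all $\rho$, are pairwise disjoint.

Put $M_1=20mC_2+4$. A **cluster** is a nonempty set consisting of the points of $E$ inside a boundary polygon $J$ of some $H_\rho$ with $\operatorname{diam}J\le M_1\rho$. For each cluster $A$, fix such a polygon $J_A$ and its scale $\rho_A$. These polygons have only finitely many possible shapes up to similarity, so their annuli have modulus $\gtrsim1$.

Any two clusters are nested or disjoint, and $E$ and its singletons are clusters. Define the children of a cluster as in Section 3. Choose base points $a_A\in A$ so that $a_A$ is the base point of a child of $A$ whenever $|A|\ge2$. Let $P_A$ be the set of base points of the children of $A$.

**Lemma 6.4.** For each cluster $A$ with $|A|\ge2$, the set $P_A\subset A$ satisfies (H) with $\kappa\gtrsim1$.

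*Proof.* Let $I$ and $r$ be as in (H). Let $\rho$ be the largest element of $2^{\mathbb Z}$ not exceeding $\min\{\rho_A,r/(10m)\}$. Since $r\le\operatorname{diam}A\le M_1\rho_A$, we have $\rho\gtrsim r$. It suffices to show that any $x,y\in I$ with $|x-y|\le\rho$ lie in the same child of $A$.

Let $V$ be the component of $H_\rho$ containing $x$ and $y$, and let $J$ be its outer boundary. The interior of $V$ is connected and misses $J_A$, because $\rho\le\rho_A$. So $V$ lies in the closed region bounded by $J_A$, and $V\cap E\subset A$. Moreover $V\subset N_{2\rho}(V\cap E)$ and $\operatorname{dist}(I,A\setminus I)\ge10\rho$. Since $V$ is connected, $V\subset N_{2\rho}(I)$.

If $\rho=\rho_A$, then $\operatorname{diam}J\le\operatorname{diam}J_A\le M_1\rho$. Otherwise $\rho>r/(20m)$, and $\operatorname{diam}J\le C_2r+4\rho\le M_1\rho$. Thus the points of $E$ inside $J$ form a cluster $B$, which contains $x$ and $y$.

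By Lemma 6.1(a), applied to $I$ with $\delta=2\rho$, every point of the nonempty set $A\setminus I$ lies outside $J$. Hence $B\subsetneq A$, and $B$ lies in a single child of $A$. ∎

By Proposition 6.3, each $P_A$ lies on a quasiline of uniformly bounded dilatation.

### 6.4. Gluing

We need a standard interpolation lemma, and include its proof.

**Lemma 6.5.** Let $\psi$ be $K$-quasiconformal, let $a\in\mathbb C$, and let $r>0$. One can modify $\psi$ inside $B(a,r)$ so that on $B(a,r/2)$ it has the form $\psi(a)+\lambda(z-a)$ with $\lambda>0$. Likewise, one can modify $\psi$ outside $B(a,r)$ so that it has this form outside $B(a,2r)$. The modified maps are quasiconformal, with dilatation depending only on $K$.

*Proof.* Normalize so that $a=\psi(a)=0$ and $r=1$. The second assertion follows from the first by conjugating with $1/z$.

Let $\mu$ be the Beltrami coefficient of $\psi$, so that $\|\mu\|_\infty\le k$ for some $k=k(K)\in(0,1)$. For $|t|<1$, let $\psi_t$ be the quasiconformal map with coefficient $t\mu/\sqrt k$ that fixes $0$ and $1$. These maps have dilatation bounded in terms of $K$. Hence there is $\varepsilon=\varepsilon(K)\in(0,1/4)$ such that $|\psi_t(z)|>\varepsilon$ whenever $|z|\ge1$.

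Moving $\{|z|\ge1\}$ by $\psi_t$ while fixing $\{|z|\le\varepsilon\}$ is therefore a holomorphic motion. Extend it to $\mathbb C$ by Słodkowski's theorem, evaluate at $t=\sqrt k$, and multiply by $\psi(1)$. The resulting map has controlled dilatation, equals $\psi$ on $\{|z|\ge1\}$, and equals $\psi(1)z$ on $\{|z|\le\varepsilon\}$. Finally, precompose with a spiral stretch that is the identity on $\{|z|\ge1\}$ and is multiplication by $2\varepsilon|\psi(1)|/\psi(1)$ on $\{|z|\le1/2\}$. ∎

*End of the proof of Theorem 2.* The annuli around the polygons $J_A$ are disjoint and have modulus $\gtrsim1$. By the measurable Riemann mapping theorem, there is a uniformly quasiconformal map that multiplies all their moduli by the same large factor. By Teichmüller's estimate, we can choose this factor so that, after replacing $E$ by its image,
$$\operatorname{dist}(A,E\setminus A)\ge100\operatorname{diam}A\quad\text{for every cluster }A\ne E.\tag{14}$$
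Here we transport the clusters and base points by the map and keep the same notation. Each $P_A$ still lies on a quasiline of uniformly bounded dilatation. Put $D_A=\bar B(a_A,4\operatorname{diam}A)$.

Fix a cluster $A$ with $|A|\ge2$, and a uniformly quasiconformal map $\psi$ with $\psi(P_A)\subset\mathbb R$. For each child $B$ of $A$, let $d_B=\operatorname{dist}(a_B,P_A\setminus\{a_B\})$. The discs with centres $a_B$ and radii $d_B/4$ are disjoint and lie within distance $2\operatorname{diam}A$ of $a_A$. By (14), the radius of $D_B$ is less than $d_B/8$.

Apply Lemma 6.5 inside each of these discs, and outside the disc with centre $a_A$ and radius $2\operatorname{diam}A$. The modifications take place in disjoint regions, so they can be made simultaneously. After composing with a translation and a positive dilation, we obtain a map $\phi_A$ with the following properties.

* It is $K_1$-quasiconformal, where $K_1=K_1(m)$.
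* It is the identity outside $D_A$.
* It maps $P_A$ into the horizontal line through $a_A$.
* On $D_B$, for each child $B$, it has the form $z\mapsto\lambda_Bz+\tau_B$ with $\lambda_B>0$.

Define maps $g_A$ by induction on the tree of clusters. For a singleton, let $g_A$ be the identity. Otherwise put
$$g_A=\begin{cases}\phi_A\circ g_B&\text{on }D_B,\text{ for each child }B\text{ of }A,\\ \phi_A&\text{elsewhere.}\end{cases}$$
By induction, $g_A$ is a quasiconformal map that is the identity outside $D_A$ and sends $A$ into the horizontal line through $a_A$. Since $\phi_A$ is conformal on each $D_B$, the dilatations do not accumulate, and $g_A$ is $K_1$-quasiconformal. The map $g_E$, followed by a translation, sends $E$ into $\mathbb R$. ∎
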